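# Counterexamples to the algebraic g-conjecture in every characteristic other than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The algebraic g-conjecture predicts that a generic Artinian reduction of the face ring of a homology sphere has the hard Lefschetz property. This is a theorem in characteristic 2. We show that it is false in every other characteristic, including 0. In odd characteristic it fails for PL spheres of dimension 6 and of every dimension at least 8. In characteristic 0 it fails because, for $q\ge3$, every $q$-dimensional complex is a subcomplex of a rational homology $2q$-sphere. In particular, doubly Cohen–Macaulay complexes need not have g-elements. We also show that generic anisotropy fails for 3-spheres in every odd characteristic.

## 1. Introduction

Let $k$ be an infinite field and $\Delta$ a finite $(d-1)$-dimensional simplicial complex. An *Artinian reduction* of its face ring is $A=k[\Delta]/(\Theta)$, where $\Theta$ is a linear system of parameters. A *g-element* is an $\ell\in A_1$ such that
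$$\ell^{d-2i}:A_i\longrightarrow A_{d-i}$$
is injective for all $i\le d/2$.

The complex $\Delta$ is a *$k$-homology sphere* (equivalently, is Gorenstein\* over $k$) if the link of every face $\sigma$, including $\emptyset$, has the $k$-homology of $S^{d-1-|\sigma|}$. Then $A$ is a Poincaré duality algebra with $\dim A_i=h_i(\Delta)$. Such a complex has the *hard Lefschetz property* if some Artinian reduction has a g-element. This implies the *weak Lefschetz property*: for some $\Theta$ and $\ell$, each map $\ell:A_j\to A_{j+1}$ is injective or surjective. A *$\mathbb Z[\frac12]$-homology sphere* is a complex that is a homology sphere over every field of characteristic other than 2.

### Previous results

Stanley [St80] proved the hard Lefschetz property for simplicial polytopes in characteristic 0. The algebraic g-conjecture asserts it for all homology spheres; see for example [BN].

Swartz [Sw] constructed g-elements for complexes with a convex-ear decomposition, and Schweig [Schw] found such decompositions for several classes of posets. These complexes are doubly Cohen–Macaulay, as are homology spheres. Björner and Swartz asked whether the conclusion extends to all doubly Cohen–Macaulay complexes [Sw, Problem 4.2]. The numerical form of their question is the closing conjecture of [Schw].

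Following Adiprasito's work [Ad], the following have been established.

* In characteristic 2, homology spheres have the hard Lefschetz property and doubly Cohen–Macaulay complexes have g-elements [PP, APP, KX]; see also [LS]. The proofs use the anisotropy theorem of Papadakis and Petrotou.
* By reduction modulo 2, every $\mathbb F_2$-homology sphere has the hard Lefschetz property in characteristic 0 [KX].
* In odd characteristic the property holds for special classes, such as strongly edge decomposable spheres [Mu]. Weaker Lefschetz statements hold for all spheres [KLS].

The full statement, over every infinite field, was announced in [APP, Theorem I].

### New results

**Theorem A.** *Let $N\ge3$ be odd, and let $d,i$ be integers with $(d+2)/3\le i<d/2$. There is a PL $(d-1)$-sphere $\Sigma$ with the following property. If $\operatorname{char}k$ divides $N$, then for every Artinian reduction $A$ of $k[\Sigma]$ and every $y\in A_{d-2i}$, multiplication by $y$ from $A_i$ to $A_{d-i}$ has a kernel of dimension at least $\binom di$.*

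So in each odd characteristic, hard Lefschetz fails for PL spheres of dimension 6 and of every dimension at least 8. Taking $d=2i+1$, weak Lefschetz fails in every even dimension at least 6.

**Theorem B.** *Let $q\ge3$. Every $q$-dimensional simplicial complex $K$ is an induced subcomplex of a $\mathbb Z[\frac12]$-homology sphere of dimension $2q$. If $K$ is flag, the homology sphere can be chosen flag.*

Thus the van Kampen–Flores theorem fails for rational homology spheres. So does the Grünbaum–Kalai–Sarkaria bound $f_q\le(q+2)f_{q-1}$ for subcomplexes of a $2q$-sphere, where $f_j$ counts $j$-dimensional faces.

**Theorem C.** *Let $r\ge1$, $d\ge7r$ and $d\equiv r \pmod 2$. There is a flag $\mathbb Z[\frac12]$-homology $(d-1)$-sphere $\Sigma$ with the following property. If $\operatorname{char}k\ne2$, then for every Artinian reduction $A$ of $k[\Sigma]$ and every $\ell\in A_1$, the map $\ell:A_j\to A_{j+1}$ is neither injective nor surjective whenever*
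$$(d-r)/2\le j<(d+r)/2 .$$

Together with the positive results above, this determines the fields over which the conjectures hold.

**Corollary.** *Let $k$ be an infinite field.*

1. *All triangulated spheres have the hard Lefschetz property over $k$ if and only if $\operatorname{char}k\in\{0,2\}$.*
2. *All $k$-homology spheres have the hard Lefschetz property over $k$ if and only if $\operatorname{char}k=2$.*
3. *All complexes that are doubly Cohen–Macaulay over $k$ have g-elements if and only if $\operatorname{char}k=2$.*

*Statements 1 and 2 also hold for the weak Lefschetz property.*

The *generic* Artinian reduction is the one in which the coefficients of $\Theta$ are independent indeterminates. It was conjectured to be *anisotropic* for homology spheres over any field, meaning that $u^2\neq0$ for each nonzero homogeneous $u$ of degree at most $d/2$; see [Fa2]. This is true in dimensions 1 and 2 [PP, Fa1]. It fails in the next dimension.

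**Theorem D.** *For every odd $N\geq 3$ there is a triangulated 3-sphere whose generic Artinian reduction, in any characteristic dividing $N$, contains a nonzero $u$ of degree 2 with $u^2=0$.*

Theorems A and C contradict [APP, Theorem I] as stated for characteristics other than 2. They do not affect the results in the list above, nor the numerical g-theorem for triangulated spheres. We do not settle the *numerical* conjectures for complexes that are Gorenstein\* or doubly Cohen–Macaulay only in characteristics other than 2.

### The idea

The obstruction to embedding a $q$-complex in $\mathbb R^{2q}$ is 2-torsion. It therefore ignores odd torsion, which face rings in odd characteristic do detect. It can also be killed by modifications that are invisible once 2 is inverted. The first observation gives Theorem A, and the second gives Theorem B.

Avramidi, Okun and Schreve [AOS] used the insensitivity of this obstruction to odd torsion to disprove the mod $p$ Singer conjecture. Theorem A rests on the same principle.

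## 2. Tools

If $K$ is a subcomplex of $\Sigma$, then $k[K]$ is a quotient of $k[\Sigma]$. Hence, for any homogeneous elements $y_1,\dots,y_s$,
$$\dim\big(k[\Sigma]/(y_1,\dots,y_s)\big)_j\ \ge\ \dim\big(k[K]/(y_1,\dots,y_s)\big)_j .\tag{1}$$

The *deleted product* $\widetilde X$ of a complex $X$ is the union of the cells $\sigma\times\tau$ with $\sigma\cap\tau=\emptyset$. Exchanging the factors is a free involution. The space $\widetilde X$ is an equivariant deformation retract of $\operatorname{Conf}(X)=\{(x,y)\in X^2:x\ne y\}$.

Besides standard algebraic topology and face ring theory [St96], we use four results.

**(T1) Schenzel's formula** [Sche]. If $M$ triangulates a closed connected $(d-1)$-manifold and $\Theta$ is a linear system of parameters, then for $0\le j\le d$,
$$\dim\big(k[M]/(\Theta)\big)_j=h_j(M)+\binom dj\sum_{s=0}^{j-2}(-1)^{j-s}\dim\widetilde H_s(M;k).$$

**(T2) Weber's theorem** [We]. Let $\dim X=n$ and $2m\ge3n+3$. If there is an equivariant map from $\widetilde X$ to $S^{m-1}$ with the antipodal action, then $X$ PL embeds in $\mathbb R^m$.

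**(T3) The Adiprasito–Patáková theorem** [AP]. If $X$ PL embeds in $S^m$, then some PL triangulation of $S^m$ contains $X$ itself, unsubdivided, as a subcomplex.

**(T4) The van Kampen obstruction** (van Kampen, Shapiro, Wu; see [Me]). Let $\dim X=q$. For an oriented $q$-simplex $a$, let $[a]\in H^q(X;\mathbb Z)$ be the class of its characteristic cochain. These classes generate $H^q(X;\mathbb Z)$.

The group $V(X)=H^{2q}(\widetilde X/\mathbb Z_2;\mathbb Z)$ is the target of the universal bilinear product $(x,y)\mapsto x\cdot y$ on $H^q(X;\mathbb Z)$ satisfying
$$x\cdot y=(-1)^q\,y\cdot x,\qquad [a]\cdot[b]=0\ \text{ whenever }a\cap b\ne\emptyset .\tag{2}$$
This restates the cellular presentation of $V(X)$. The generators are pairs of disjoint $q$-simplices, and the coboundary relations are $(\delta\rho)\cdot b=0$ for $(q-1)$-simplices $\rho$.

Let $g:X\to\mathbb R^{2q}$ be linear on simplices, with vertices in general position. Write $I_g(a,b)$ for the intersection number of $g(a)$ and $g(b)$, and put
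$$o(X)=\sum_{\{a,b\}:\ a\cap b=\emptyset}I_g(a,b)\,[a]\cdot[b]\ \in V(X).$$
This class is independent of $g$, and $2\,o(X)=0$. If $q\ge3$ and $o(X)=0$, then $X$ PL embeds in $\mathbb R^{2q}$.

## 3. PL spheres in odd characteristic

**Proposition 3.1.** *Let $M$ be a closed connected triangulated PL $m$-manifold with the $\mathbb F_2$-homology of $S^m$. If $n\ge1$ and $2m\ge3n+3$, then the $n$-skeleton $K$ of $M$ PL embeds in $\mathbb R^m$.*

*Proof.* The hypotheses give $n\le m-2$. Remove the interior of one facet of $M$ to obtain $M_0\supset K$, and let $U$ be the interior of $M_0$. Put $E=\widetilde{M_0}$ and $B=E/\mathbb Z_2$.

*Step 1: $H^j(B;\mathbb F_2)=0$ for $j\ge m$.* Use $\mathbb F_2$ coefficients. The groups $H_c^*(U)$ and $H^*_c(U\times U)$ are concentrated in degrees $m$ and $2m$ respectively. By the exact sequence for the diagonal, $H_c^*(\operatorname{Conf}U)$ is concentrated in degrees $m+1$ and $2m$. By Poincaré duality, $H_*(\operatorname{Conf}U)$ is concentrated in degrees $0$ and $m-1$.

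A collar gives $\operatorname{Conf}U\simeq\operatorname{Conf}M_0\simeq E$, so $H^j(E)=0$ for $j\ge m$. The exact transfer sequence
$$H^j(E)\to H^j(B)\to H^{j+1}(B)$$
shows that $H^j(B)$ injects into $H^{j+1}(B)$ for $j\ge m$. Since $B$ is a finite complex, these groups vanish.

*Step 2: for every finitely generated abelian group $G$ with an involution, the twisted cohomology group $H^j(B;G)$ is finite of odd order for $j\ge m$.* The modules $G/2G$ and $\ker(2:G\to G)$ have filtrations whose quotients are the trivial module $\mathbb F_2$. By Step 1, their cohomology vanishes in degrees at least $m$. Therefore both maps
$$H^j(B;G)\to H^j(B;2G)\to H^j(B;G)$$
are onto. So multiplication by 2 is onto on the finitely generated group $H^j(B;G)$, which proves the claim.

*Step 3: there is an equivariant map from the $2n$-skeleton of $E$ to $S^{m-1}$.* One exists on the $(m-1)$-skeleton, because the action is free and $S^{m-1}$ is $(m-2)$-connected. Suppose that $\varphi$ is defined on the $j$-skeleton, where $m-1\le j<2n$. Its obstruction class lies in $H^{j+1}(B;\pi_j(S^{m-1}))$, so it has some odd order $e$.

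Let $\psi:S^{m-1}\to S^{m-1}$ be the iterated suspension of the map $z\mapsto z^e$ of the circle. It commutes with the antipodal map because $e$ is odd. Since $j\le2m-4$, Freudenthal's theorem shows that every element of $\pi_j(S^{m-1})$ is a suspension. Hence $\psi$ acts on this group as multiplication by $e$.

The obstruction class of $\psi\varphi$ therefore vanishes. After modification on the $j$-cells, $\psi\varphi$ extends equivariantly to the $(j+1)$-skeleton. This completes the induction.

Finally, $\widetilde K$ lies in the $2n$-skeleton of $E$, so (T2) applies. ∎

**Proof of Theorem A.** The hypotheses imply $i\ge3$ and $d\ge i+4$.

Attach a disc to a circle by a map of degree $N$, triangulate the result, and embed it in $\mathbb R^5$. Suspending $i-1$ times gives a polyhedron in $\mathbb R^{i+4}\subset S^d$ whose only reduced integral homology is $\mathbb Z/N$ in degree $i$. Let $W$ be its regular neighbourhood in $S^d$, and let $M$ be a PL triangulation of $\partial W$.

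By Mayer–Vietoris and Alexander duality, for $j\le d-2$,
$$\widetilde H_j(M;\mathbb Z)\cong\widetilde H_j(W;\mathbb Z)\oplus\widetilde H^{d-1-j}(W;\mathbb Z)\cong(\mathbb Z/N)^{t_j},
\qquad t_j=\delta_{j,i}+\delta_{j,d-i-2}.$$
So $M$ is a closed connected orientable $(d-1)$-manifold. It is a homology sphere over both $\mathbb F_2$ and $\mathbb Q$. In particular, $h_i(M)=h_{d-i}(M)$.

Let $K$ be the $(d-i-1)$-skeleton of $M$. The assumption $3i\ge d+2$ says exactly that $2(d-1)\ge3(d-i-1)+3$. By Proposition 3.1 and (T3), $K$ is a subcomplex of a PL $(d-1)$-sphere $\Sigma$.

Now let $\operatorname{char}k$ divide $N$. Then $\dim\widetilde H_s(M;k)=t_s+t_{s-1}$ for $s\le d-2$, and the sum in (T1) telescopes:
$$\dim\big(k[M]/(\Theta)\big)_j=h_j(M)+\binom dj t_{j-2}.$$
We have $t_{d-i-2}\ge1$, and $t_{i-2}=0$ because $2i\neq d$. Comparing degrees $i$ and $d-i$, we obtain
$$\dim\big(k[M]/(\Theta,y)\big)_{d-i}\ge\binom di\tag{3}$$
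for every form $y$ of degree $d-2i$.

Systems of parameters are Zariski dense among $d$-tuples of linear forms, and the left side of (3) is upper semicontinuous in $\Theta$. So (3) holds for every $d$-tuple $\Theta$ of linear forms.

The rings $k[M]$ and $k[K]$ agree in degrees at most $d-i$. By (1) and (3), for every Artinian reduction $A$ of $k[\Sigma]$, the cokernel of $y:A_i\to A_{d-i}$ has dimension at least $\binom di$. Since $\dim A_i=\dim A_{d-i}$, so does the kernel. ∎

## 4. Homology spheres containing any given complex

We replace $K$ by a complex that embeds in a sphere and maps onto $K$ with acyclic fibres. We then contract those fibres inside the sphere.

We use the Vietoris–Begle theorem in the following form: a proper surjective PL map with $k$-acyclic fibres induces an isomorphism on cohomology with coefficients in $k$. It follows that a composite of such maps again has $k$-acyclic fibres.

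### 4.1. Contracting acyclic fibres

The next lemma is a simplicial form of Wilder's monotone mapping theorem. The relative subdivision in its proof is the one used in [AP].

**Lemma 4.1.** *Let $X$ be a subcomplex of a PL $m$-sphere $S$, and let $f:X\to K$ be a surjective simplicial map. There is a complex $\Sigma$, containing $K$ as an induced subcomplex, which is a $k$-homology $m$-sphere for every field $k$ over which all fibres of $f$ are acyclic. If $K$ is flag, so is $\Sigma$.*

*Proof.* Perform stellar subdivisions at all faces of $S$ not in $X$, in order of decreasing dimension. In the resulting sphere $S_0$, the subcomplex $X$ is induced. So $\tau\cap X$ is a simplex, possibly empty, for every $\tau\in S_0$.

Repeat the operation to obtain $S_1$, and write $b_\tau$ for the vertex corresponding to $\tau\in S_0\setminus X$. The faces of $S_1$ are those of $X$, together with the sets
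$$\sigma\cup\{b_{\tau_1},\dots,b_{\tau_s}\},\qquad s\geq 1,\quad \tau_1\subsetneq\dots\subsetneq\tau_s,\quad\sigma\subseteq\tau_1\cap X.$$
Define $\Sigma$ to consist of the faces of $K$, together with the sets of the same form in which $\sigma\subseteq f(\tau_1\cap X)$. By this description $K$ is induced in $\Sigma$. If $K$ is flag, then every set of pairwise adjacent vertices of $\Sigma$ is a face.

Extend $f$ to a surjective simplicial map $F:S_1\to\Sigma$ by fixing each $b_\tau$. For $y\in K$ we have $F^{-1}(y)=f^{-1}(y)$. Any other point $y$ is interior to a face with a nonempty chain $\tau_1\subsetneq\dots\subsetneq\tau_s$. Its fibre lies in the single simplex $(\tau_1\cap X)\cup\{b_{\tau_1},\dots,b_{\tau_s}\}$, on which $F$ is linear, so the fibre is convex.

Suppose that the fibres of $f$ are $k$-acyclic. Then so are those of $F$, and $\Sigma$ has the $k$-cohomology of $S^m$. Let $y$ be interior to a nonempty face $\eta$. Vietoris–Begle and Alexander duality give
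$$\widetilde H^{j-|\eta|}(\operatorname{lk}\eta)\cong H^j(\Sigma,\Sigma\setminus y)\cong H^j\big(S_1,S_1\setminus F^{-1}(y)\big)\cong H_{m-j}\big(F^{-1}(y)\big).$$
The last group is $k$ for $j=m$ and zero otherwise. Hence $\Sigma$ is a $k$-homology $m$-sphere. ∎

### 4.2. Killing the van Kampen obstruction

The construction below replaces triangles by projective planes, in the spirit of Pontryagin's surfaces.

**Proposition 4.2.** *Let $\dim K=q\ge3$. There are a $q$-complex $X$ that PL embeds in $\mathbb R^{2q}$ and a surjective simplicial map $f:X\to K$ whose fibres are acyclic over every field of characteristic other than 2.*

*Proof.* **Step 1: a subdivision.** Let $Y$ be a complex with totally ordered vertices. Map its derived subdivision to $Y$ by sending the vertex corresponding to a face to the least vertex of that face.

This map is a composite of maps that each undo one stellar subdivision, by sending the new vertex to a vertex of the subdivided face. The fibres of each such map are points or segments. So the composite has acyclic fibres.

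Apply this construction to $K$ and to its derived subdivision, ordering the vertices of the latter with the original vertices first. We obtain a simplicial map $s:K_1\to K$, where $K_1$ is a second derived subdivision, with three properties:

* its fibres are acyclic over every field;
* it maps each simplex of $K$ into itself, so it is homotopic to the identity;
* for each vertex $v$ of $K$, it maps the closed star $\operatorname{st}_{K_1}(v)$ to $v$.

**Step 2: the complex $X$.** Let $R$ be the six-vertex triangulation of $\mathbb{RP}^2$. Choose three vertices that do not span a triangle. They span an induced, noncontractible 3-cycle, whose complement in $R$ is an open disc.

For each $q$-simplex $\alpha$ of $K$ and each vertex $v\in\alpha$, choose a triangle $t$ of $K_1$ that contains $v$ and has its relative interior in the interior of $\alpha$. Its link $L$ is a $(q-3)$-sphere, and its star $t*L$ lies in $\operatorname{st}_{K_1}(v)$. Identify $\partial t$ with the chosen 3-cycle in a fresh copy of $R$, and replace $t*L$ by
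$$G_{\alpha,v}=R*L,$$
glued along $\partial t*L$. No simplex contains two of the chosen triangles, so these replacements do not interfere with each other. Call the result $X$.

Let $\varphi:X\to K_1$ fix the vertices of $K_1$ and send the three new vertices of $G_{\alpha,v}$ to $v$. Put $f=s\varphi$, so that $f(G_{\alpha,v})=v$.

Over points that are not vertices of $K$, the fibres of $f$ and $s$ coincide. The fibre $f^{-1}(v)$ is obtained from $s^{-1}(v)$ by the replacements above. In characteristic other than 2, both $R*L$ and $t*L$ are acyclic, so $\varphi$ induces an isomorphism between their homology groups relative to $\partial t*L$. By excision and the five lemma, $f^{-1}(v)$ is acyclic.

**Step 3: top cohomology.** Call a $q$-simplex of $X$ *new* if it lies in some $G_{\alpha,v}$, and *old* otherwise. Each belongs to a unique $q$-simplex $\alpha$ of $K$. Orient each $\alpha$, and orient its old simplices compatibly. An old simplex $a$ belonging to $\alpha$ satisfies $[a]=s^*[\alpha]$ in $K_1$. Pulling back by $\varphi$ gives
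$$[a]=f^*[\alpha]\quad\text{in }H^q(X;\mathbb Z).\tag{4}$$

The group $H^2(R,\partial t;\mathbb Z)$ is infinite cyclic, and each triangle of $R$ represents a generator. The connecting map from $H^1(\partial t;\mathbb Z)$ has cokernel $H^2(R;\mathbb Z)=\mathbb Z/2$. So $\varphi:(R,\partial t)\to(t,\partial t)$ has degree $\pm2$.

Taking the join with the sphere $L$, we obtain a class $m_{\alpha,v}\in H^q(X;\mathbb Z)$ such that
$$2m_{\alpha,v}=f^*[\alpha],\qquad[a]=\pm m_{\alpha,v}\ \text{ for every $q$-simplex $a$ of }G_{\alpha,v}.\tag{5}$$
Some $q$-simplex of $G_{\alpha,v}$ contains $v$. Hence (2) gives
$$m_{\alpha,v}\cdot m_{\beta,v}=0\quad\text{in }V(X)\qquad\text{whenever }v\in\alpha\cap\beta.\tag{6}$$

**Step 4: computing $o(X)$.** Take a simplexwise linear map $g:K\to\mathbb R^{2q}$ with vertices in general position. We claim that
$$o(X)=\sum_{\{\alpha,\beta\}:\ \alpha\cap\beta=\emptyset}I_g(\alpha,\beta)\,f^*[\alpha]\cdot f^*[\beta].\tag{7}$$

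Place the vertices of $K_1$ so that the stars of the original vertices are very small. Then the sets $g(\operatorname{st}_{K_1}v)$ are pairwise disjoint, and $g(\operatorname{st}_{K_1}v)$ misses $g(\beta)$ whenever $v\notin\beta$. Compute $o(X)$ using a small generic perturbation of $g\varphi$. Consider the contribution of $q$-simplices $a,b$ of $X$ belonging to $\alpha,\beta$.

Suppose first that $\alpha\cap\beta=\emptyset$. The images of $a$ and $b$ can meet only if both are old. The intersection numbers of these old pairs add up to $I_g(\alpha,\beta)$. By (4), they contribute the corresponding term of (7).

Suppose next that $\alpha$ and $\beta$ share a vertex $u$; we allow $\alpha=\beta$. There are two cases.

* One simplex, say $a$, is old. Then $[a]=2m_{\alpha,u}$. By (4) and (5), $2[b]$ is an integer multiple of $m_{\beta,u}$. So $[a]\cdot[b]=m_{\alpha,u}\cdot2[b]=0$ by (6).
* Both are new, with $a\in G_{\alpha,v}$ and $b\in G_{\beta,w}$. If $v=w$, then $[a]\cdot[b]=0$ by (6). If $v\ne w$, their images are disjoint.

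These pairs contribute nothing, which proves (7).

**Step 5: $o(X)=0$.** By (5), the image of $f^*$ lies in $2H^q(X;\mathbb Z)$. For $x,y\in H^q(K;\mathbb Z)$, choose $x',y'$ with $2x'=f^*x$ and $2y'=f^*y$, and define
$$\langle x,y\rangle=2\,x'\cdot y'=f^*x\cdot y'=x'\cdot f^*y\ \in V(X).$$
The last two expressions show that this is independent of both choices. It is therefore bilinear and $(-1)^q$-symmetric.

If $\alpha$ and $\beta$ share a vertex $v$, then $\langle[\alpha],[\beta]\rangle=2\,m_{\alpha,v}\cdot m_{\beta,v}=0$. By the universal property in (T4), there is a homomorphism $h:V(K)\to V(X)$ with $h(x\cdot y)=\langle x,y\rangle$.

Since $f^*x\cdot f^*y=2\langle x,y\rangle$, equation (7) gives
$$o(X)=2\,h(o(K))=h(2\,o(K))=0.$$
By (T4), $X$ PL embeds in $\mathbb R^{2q}$. ∎

### 4.3. Proofs of Theorems B and C

**Proof of Theorem B.** Take $f:X\to K$ from Proposition 4.2. By (T3), $X$ is a subcomplex of a PL $2q$-sphere. Apply Lemma 4.1. ∎

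**Proof of Theorem C.** Write $d=\sum_{s=1}^r(2q_s+1)$ with every $q_s\ge3$, and put
$$a=\sum_{s=1}^r(q_s+1)=(d+r)/2.$$
Let $K_s$ be the join of $q_s+1$ discrete sets of $n$ points each. By Theorem B, it lies in a flag $\mathbb Z[\frac12]$-homology $2q_s$-sphere $\Sigma_s$. Then $\Sigma=\Sigma_1*\dots*\Sigma_r$ is a flag $\mathbb Z[\frac12]$-homology $(d-1)$-sphere containing $K=K_1*\dots*K_r$.

The complex $K$ has $an$ vertices and $n^a$ faces of cardinality $a$. For any $d+1$ linear forms $\Theta,\ell$, we therefore have
$$\dim\big(k[K]/(\Theta,\ell)\big)_a\ \ge\ n^a-(d+1)(an)^{a-1}.$$
Choose $n>(d+1)a^{a-1}$, so that the right side is positive.

By (1), $A/\ell A$ is nonzero in degree $a$, and hence in every degree from $0$ to $a$. So $\ell:A_j\to A_{j+1}$ is not surjective for $0\le j<a$. By Poincaré duality, this map is the transpose of $\ell:A_{d-j-1}\to A_{d-j}$. It is therefore not injective for $d-a\le j<d$. ∎

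## 5. Failure of anisotropy for 3-spheres

We express the square of a particular class in $A_2$ through a classical invariant of spatial graphs.

### 5.1. The invariant

Write $v',v''$ for the two copies of a vertex $v$ in $Y*Y$. The *deleted join* $J(Y)$ consists of the faces $\sigma'\cup\tau''$ with $\sigma\cap\tau=\emptyset$. An embedding of $Y$ in the unit sphere $S^3\subset\mathbb R^4$ gives a map
$$\gamma:J(Y)\to S^3,\qquad tx\oplus(1-t)y\longmapsto\frac{tx-(1-t)y}{\|tx-(1-t)y\|}.$$

For the complete graph $K_5$ on $\{1,\dots,5\}$, the deleted join is a 3-sphere, as Flores observed. Its fundamental cycle is
$$Z=\sum\operatorname{sgn}(v_1v_2v_3v_4v_5)\,(v_1',v_2',v_3'',v_4''),$$
with one term for each of its 30 facets, where $v_5$ is the remaining vertex. Exchanging the two factors preserves $Z$. Let $\nu$ be the degree of $\gamma$ on $J(K_5)$. This is a form of the Simon invariant; see [Ta].

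**Lemma 5.1.** *Every odd integer occurs as $\nu$ for some triangulation of $S^3$ containing $K_5$ as a subcomplex.*

*Proof.* The map $\gamma$ is equivariant, so $\nu$ is odd by the Borsuk–Ulam theorem.

Move a PL embedding by a homotopy $g_s$ in which one edge passes once, transversally, through a disjoint edge. The map $tg_s(x)-(1-t)g_s(y)$ from $J(K_5)\times[0,1]$ to $\mathbb R^4$ has exactly two zeros, exchanged by the involution. They have the same sign, because both the involution and $-\mathrm{id}_{\mathbb R^4}$ preserve orientation. So $\nu$ changes by $\pm2$. Either sign can be obtained, by approaching the edge from the appropriate side. Hence all odd values occur for PL embeddings.

To realize an embedding by a subcomplex, start with $K_5$ in the boundary of the 4-simplex. Subdivide away from $K_5$ until it has a triangulated regular neighbourhood $H$. Any two orientable three-dimensional regular neighbourhoods of a graph are PL homeomorphic relative to the graph. So $H$ also triangulates a regular neighbourhood of the given embedding. The triangulation of $\partial H$ extends over the exterior, since a PL triangulation of the boundary of a compact PL manifold always extends [Ar]. ∎

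### 5.2. Proof of Theorem D

Let $\Sigma\supset K_5$ triangulate $S^3$ with $\nu=N$, and let $A$ be its generic Artinian reduction. Let $a_v$ be the vector of coefficients of $x_v$ in $\Theta$, so that $\sum_va_vx_v=0$ in $A$. For an ordered set $F$ of four vertices, let $[F]$ be the determinant of the corresponding vectors, and let $x^F=\prod_{v\in F}x_v$.

For each triangle $\rho$ we have $x^\rho\sum_w[w,\rho]x_w=0$. Consequently $\varepsilon=[F]x^F$ is the same element for all positively oriented facets $F$. It spans $A_4\neq0$.

**A diagonal element.** Let $c$ be an integral simplicial 3-cocycle on $J(\Sigma)$ representing the pullback under $\gamma$ of the orientation class of $S^3$. It takes the value $1$ on the first copy of $\Sigma$, and $c(Z)=\nu$. Extend $c$ by zero to $\Sigma*\Sigma$. Then $\delta c$ is supported on faces containing both copies of some vertex.

In $A\otimes A$ put
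$$z_{v'}=x_v\otimes1,\qquad z_{v''}=-1\otimes x_v,$$
and set $a_{v'}=a_{v''}=a_v$. Then $\sum_wa_wz_w=0$. Define
$$D=\sum_Fc(F)\,[F]\,z^F,$$
summing over the 3-faces of $\Sigma*\Sigma$. Each term is independent of the ordering of $F$.

Multiply $D$ by $z_w$. In the terms with $F=(w,\rho)$, substitute $[w,\rho]z_w=-\sum_{u\ne w}[u,\rho]z_u$. Collecting squarefree monomials gives
$$z_wD=\sum_{F\not\ni w}[F]\;\delta c(w,F)\;z_wz^F,$$
where $F\cup\{w\}$ ranges over the 4-faces containing $w$.

Consider a nonzero term. The set $F$ does not contain both copies of a vertex, since $[F]\ne0$. The set $F\cup\{w\}$ does, since $\delta c(w,F)\ne0$. So $F$ contains the other copy of $w$. As $\delta c$ is alternating,
$$z_{v'}D=\sum_\rho[v,\rho]\;\delta c(v',v'',\rho)\;z_{v'}z_{v''}z^\rho=-z_{v''}D.$$
It follows that $(y\otimes1)D=(1\otimes y)D$ for all $y\in A$.

Let $D_j$ be the component of $D$ in $A_j\otimes A_{4-j}$. Then $D_4=\varepsilon\otimes1$. Comparing components in $A_4\otimes A_2$ gives
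$$(y\otimes1)D_2=\varepsilon\otimes y\qquad\text{for all }y\in A_2.\tag{8}$$

**The isotropic class.** Define nonzero scalars $p_1,\dots,p_5$ by
$$[v_1v_2v_3v_4]=\operatorname{sgn}(v_1v_2v_3v_4v_5)\,p_{v_5},$$
and set $p_v=0$ at all other vertices. By Cramer's rule, $\sum_vp_va_v=0$. Every pair in $\{1,\dots,5\}$ is an edge of $\Sigma$. So the evaluation $x_v\mapsto p_v$ defines a nonzero linear functional $\lambda$ on $A_2$.

Put $u=(\mathrm{id}\otimes\lambda)(D_2)\in A_2$. By (8), $yu=\lambda(y)\varepsilon$ for all $y\in A_2$. In particular, $u\ne0$. Moreover,
$$\lambda(u)=\sum c(v_1',v_2',v_3'',v_4'')\,[v_1v_2v_3v_4]\,p_{v_1}p_{v_2}p_{v_3}p_{v_4}=p_1p_2p_3p_4p_5\;c(Z),$$
where the sum is over the facets of $J(K_5)$. Therefore
$$u^2=\nu\,p_1p_2p_3p_4p_5\,\varepsilon .$$
This vanishes when the characteristic divides $\nu=N$. ∎

In characteristic 2 the same square is nonzero, because the Borsuk–Ulam theorem forces $\nu$ to be odd.

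## 6. Remaining questions

1. Does the numerical g-conjecture hold for all rational homology spheres? By Theorem C, a proof cannot proceed by finding a Lefschetz element in the face ring. The same question applies to the numerical Björner–Swartz conjecture outside characteristic 2.
2. Can hard Lefschetz fail in dimension 4, 5 or 7? The embedding theorems used here do not reach these cases.
3. Do boundaries of simplicial polytopes have the hard Lefschetz property in odd characteristic?
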